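\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\rgen}{r_{\mathrm{gen}}}
\newcommand{\rmax}{r_{\mathrm{max}}}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\al}{al}
\newcommand{\defining}[1]{\textbf{#1}}

\title{The maximum Waring rank in five or more variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14N07. Secondary: 15A69, 14M25}
\keywords{Waring rank, maximum rank, generic rank}

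\begin{document}

\begin{abstract}
In any fixed number $n\geq 5$ of variables, the maximum Waring rank exceeds the generic rank by at most a constant, independent of the degree.
The previous upper bound was about twice the generic rank.
The same holds for the Veronese re-embeddings of every irreducible projective variety of dimension at least $4$.
The range $n \geq 5$ is sharp: in $2$, $3$, or $4$ variables the difference is unbounded.
\end{abstract}
\maketitle

\section{Introduction}

The \defining{Waring rank} $r(F)$ of a complex form $F$ of degree $d$ is the smallest number of $d$th powers of linear forms having $F$ in their span.
Special forms can need more powers than general ones. Thus
\[
 x^2y=\tfrac16\big\{(x+y)^3-(x-y)^3-2y^3\big\}
\]
has rank $3$, although a general binary cubic has rank $2$.
Write $\rgen(n,d)$ for the rank of a general form of degree $d$ in $n$ variables, and $\rmax(n,d)$ for the largest rank of any such form.
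Alexander and Hirschowitz \cite{AH} proved that for $d\geq 3$, with four exceptions,
\[
 \rgen(n,d)=\left\lceil \frac1n\binom{n+d-1}{n-1}\right\rceil .
\]

Much less is known about $\rmax(n,d)$.
Buczy\'nski and Teitler \cite{BT} raise the question of whether $\rmax(n,d)-\rgen(n,d)$ is unbounded.
We answer it for every fixed $n$.

In few variables the difference is large.
Classically $\rmax(2,d)=d$.
For ternary forms $\rmax(3,d)=d^2/4+O(d)$, by \cite{CCG} and \cite{DP}, against $\rgen(3,d)=d^2/6+O(d)$.
For quaternary forms of odd degree $d\geq 3$ the difference is positive \cite{BT}.
In general Blekherman and Teitler \cite{BlT} proved $\rmax\leq 2\rgen$, and this was lowered to $2\rgen-1$ in \cite{BHMT}; see \cite{J,BDP} for bounds that are better in some small cases.
To our knowledge the asymptotic factor $2$ has not been improved for any fixed $n\geq 4$.
In the related setting of $n\times n\times n$ tensors, Buczy\'nski and Micha{\l}ek \cite{BM} recently showed that the maximum rank is $n^2/3+O(n^{3/2})$, so that it has the same leading term as the generic rank.

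We show that for forms in five or more variables, the two ranks agree in all terms except possibly the constant one.

\begin{theorem}\label{thm:forms}
For every $n\geq 5$ there is a constant $C_n$ such that
\[
 \rmax(n,d)\leq \rgen(n,d)+C_n \qquad\text{for all } d.
\]
\end{theorem}

This is a special case of a statement about arbitrary varieties.
The rank of a point with respect to a projective variety is the least number of points of the variety whose span contains it.
Let $\nu_d$ be the $d$th Veronese map, and let $\rgen(\nu_d X)$ and $\rmax(\nu_d X)$ be the generic and maximum ranks on the span of $\nu_d(X)$.

\begin{theorem}\label{thm:varieties}
Let $X\subseteq \PP V$ be an irreducible complex projective variety of dimension $m\geq 4$, with Hilbert function $h_X$.
There is a constant $C_X$ such that for all $d\geq 1$,
\[
 \frac{h_X(d)}{m+1}\leq \rgen(\nu_d X)\leq \rmax(\nu_d X)\leq \frac{h_X(d)}{m+1}+C_X .
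\]
\end{theorem}

Both theorems fail one dimension lower.
We check this in Proposition~\ref{prop:four}, by a short extension of the argument of \cite{BT} along lines proposed at the end of that paper.
This gives the following; see Table~\ref{table:gap}.

\begin{cor}\label{cor:dichotomy}
Fix $n\geq 2$. The difference $\rmax(n,d)-\rgen(n,d)$ is a bounded function of $d$ if and only if $n\geq 5$.
\end{cor}

\begin{table}[htb]
\begin{tabular}{lll}
\toprule
variables & $\rmax(n,d)-\rgen(n,d)$ & source\\
\midrule
$n=2$ & $\lceil d/2\rceil-1$ & classical\\
$n=3$ & $d^2/12+O(d)$ & \cite{CCG,DP}\\
$n=4$ & unbounded & Proposition~\ref{prop:four}, after \cite{BT}\\
$n\geq 5$ & bounded & Theorem~\ref{thm:forms}\\
\bottomrule
\end{tabular}
\medskip
\caption{Maximum minus generic rank, for fixed $n$ and growing $d$.}\label{table:gap}
\end{table}

Our starting point is the criterion of \cite{BM}: a decomposition of zero whose tangent spaces span the ambient space bounds the rank of every point.
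Such decompositions can be patched together from subsets of the monomials, but each subset wastes some terms.
So we must use boundedly many subsets, each with bounded waste.
Our subsets are \emph{tubes}, arbitrarily long stacks of layers of bounded size.
In Section~\ref{sec:tubes} we show that a tube wastes terms only at its two ends.
In Section~\ref{sec:rank} we cut a large polytope into boundedly many tubes, by slicing it with hyperplanes on which lattice points are very sparse.

Several tools are adapted from elsewhere.
The patching is in the manner of Viro \cite{V}, and limits of tangent spaces are taken as in Draisma's tropical method \cite{Dr}.
Sharing a tangent space between adjacent layers is an idea of the differential Horace method \cite{AH}, and our use of symmetry resembles the classical uniform position principle.
To pass from monomials to varieties we use Newton--Okounkov bodies \cite{LM}, with a flag as in \cite{AKL}.

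\section{Preliminaries}

All varieties are complex.
A \defining{regular zero} of a holomorphic map to a vector space is a zero at which the differential is surjective.
By the implicit function theorem, a regular zero persists under small locally uniform perturbations of the map.
For an algebraic map, a connected set of regular zeros lies on exactly one irreducible component of the zero set, and meets no other.

\begin{lemma}[{cf.\ \cite[Lemma 2.1]{BM}}]\label{lem:criterion}
Let $\phi$ be a holomorphic map from a manifold to a vector space $E$.
If $(c_i,u_i)_{i\leq r}\mapsto \sum c_i\phi(u_i)$ has a regular zero, then every vector of $E$ is a linear combination of $r$ values of $\phi$.
\end{lemma}
\begin{proof}
The image contains a neighborhood of $0$ and is closed under scaling.
\end{proof}

For a finite set $M\subset\Z^l$ and $x\in(\C^*)^l$ put $v_M(x)=(x^a)_{a\in M}\in\C^M$.
If $M'\subseteq M$ we regard $\C^{M'}$ as a subspace of $\C^M$.
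Following \cite{BM}, a \defining{regular cancellation} on $M$ of length $r$ is a regular zero of
\[
 \Phi\colon (\C\times(\C^*)^l)^r\to\C^M,\qquad (c_i,x_i)_{i\leq r}\mapsto\sum c_i\,v_M(x_i).
\]
We call $c_i$ the coefficient and $x_i$ the position of the $i$th point.
Let $\partial_1,\dotsc,\partial_l$ be the logarithmic partial derivatives, so $\partial_jx^a=a_jx^a$.
The vectors of a \defining{double point} at $x$ are $v_M(x),\partial_1v_M(x),\dotsc,\partial_lv_M(x)$.
A \defining{simple point} has only the vector $v_M(x)$.
The image of $d\Phi$ is spanned by the double points $x_i$ with $c_i\neq0$ and the simple points $x_i$ with $c_i=0$.

Let $\rho(M)$ be the least length of a regular cancellation on $M$, and define the \defining{excess}
\[
 \ex(M)=\rho(M)-\frac{|M|}{l+1}.
\]
Taking zero coefficients and general positions shows $\rho(M)\leq|M|$.
Also $\rho$ is monotone under inclusion, and invariant under affine automorphisms of $\Z^l$.

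\begin{lemma}\label{lem:patch}
Let $\psi_1,\dotsc,\psi_r$ be affine functions on $\R^l$, not necessarily distinct.
Put $\psi=\max\psi_i$ and $M_i=\{a\in M\mid \psi_i(a)=\psi(a)\}$.
If the map $(c_i,x_i)_{i\leq r}\mapsto\sum c_iv_{M_i}(x_i)\in\C^M$ has a regular zero, then $\rho(M)\leq r$.
\end{lemma}
\begin{proof}
The map with coordinates $\sum_i c_i\tau^{\psi(a)-\psi_i(a)}x_i^a$ tends to the given one as $\tau\to0^+$, so it has a regular zero for small $\tau$.
The factor $\tau^{\psi(a)}$ rescales a coordinate of the target, and $\tau^{-\psi_i(a)}$ can be absorbed into $c_i$ and $x_i$.
\end{proof}

Suppose $\R^l$ is divided into the regions where one of finitely many affine functions is largest, for instance by parallel hyperplanes.
Adding small constants removes any ties on $M$.
This gives a partition $M=\bigsqcup M_i$ in which every point is assigned to a region containing it.
We call this \defining{cutting} $M$. By Lemma~\ref{lem:patch},
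\begin{equation}\label{eq:cut}
 \ex(M)\leq\sum\ex(M_i).
\end{equation}

Next we observe that one spare point makes all the points of a cancellation interchangeable.

\begin{lemma}\label{lem:symmetric}
Let $Z$ be a regular cancellation on $M$ of length $r-1<|M|$, with nonzero coefficients, and let $q\in\Z^l\setminus M$.
Let $Y$ be the component of $\Phi^{-1}(0)$, in length $r$, that contains the tuples $(Z,(0,x))$ for $x\in(\C^*)^l$.
Then $Y$ is invariant under permutations of the $r$ points.
A general member $(c_i,x_i)_{i\leq r}$ of $Y$ is regular, and
\begin{enumerate}
\item all $c_i$ are nonzero;
\item up to scale, $\sum c_iv_M(x_i)=0$ is the only linear relation among the $v_M(x_i)$;
\item $\sum c_ix_i^q\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $x_r=x_i$ and transfer the coefficient of the $i$th point linearly to the $r$th.
One of the two coefficients is always nonzero, so this is a path of regular zeros.
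Hence the transposition $(i\ r)$ preserves $Y$.
These transpositions generate the symmetric group, and (1) follows as well.

Suppose that for a general member the space $L$ of relations has dimension at least $2$.
The coordinate functions span $L^*$, so they are not all proportional, and by symmetry no two of them are.
So some relation $c'$ has $c'_r=0$ and all other entries nonzero.
The tuple $(c'_i,x_i)_i$ lies in $Y$, since $L$ is irreducible.
The double points $x_1,\dotsc,x_{r-1}$ span $\C^M$, since those of $Z$ do.
Thus we may move $x_r$ arbitrarily, through regular zeros, without leaving $Y$.
In other words, the closure $\overline Y$ of the set of positions of members of $Y$ contains $\{(x_1,\dotsc,x_{r-1})\}\times(\C^*)^l$.
On a dense open subset of $\overline Y$, which contains our general point, the last vector is in the span of the others, by (1).
So $v_M(x_1),\dotsc,v_M(x_{r-1})$ span a general $v_M(x)$, and hence $\C^M$.
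This contradicts $r-1<|M|$ and proves (2).

Suppose $\sum c_ix_i^q$ vanishes on $Y$.
Its differential at $(Z,(0,x))$ is then $\lambda\circ d\Phi$ for a linear form $\lambda$ on $\C^M$.
As $Z$ is regular, $\lambda$ is determined by $Z$ and is independent of $x$.
Differentiating in $c_r$ gives $x^q=\lambda(v_M(x))$ for all $x$, which is impossible.
\end{proof}

\section{Cancellations on layers and tubes}\label{sec:tubes}

Fix $m\geq4$ and put $n=m+1$, $\mu=m-1$, $\TT=(\C^*)^\mu$.
We view $\Z^m=\Z^\mu\times\Z$ as a stack of \defining{layers}.
A double point in a single layer has $m$ vectors.

Let $K\subset\R^\mu$ be a convex body and $N=\vol K$.
A finite set $H\subset\Z^\mu$ is \defining{$\eta$-close} to $K$ if $K$ contains a ball of radius $1/\eta$, and $H$ differs from $K\cap\Z^\mu$ in at most $\eta N$ points.
In this section $o(N)$ refers to $\eta\to0$, uniformly in $K$ and $H$.
If the ball is centered at $0$, the points within distance $s$ of $\partial K$ lie between $(1-s\eta)K$ and $(1+s\eta)K$.
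So $K$ has $N+o(N)$ lattice points, and only $o(N)$ lattice points are within a fixed distance of $\partial K$.
It follows that only $o(N)$ lines parallel to a coordinate axis meet $K\cap\Z^\mu$, and that any affine hyperplane contains only $o(N)$ points of $H$.

We begin with an explicit cancellation on one layer. Let
\[
 \Lambda=\{b\in\Z^\mu\mid b_1+2b_2+\dotsb+\mu b_\mu\equiv0 \pmod m\},
\]
and let $\Lambda(H)$ be the set of $b\in\Lambda$ whose cube $b+\{0,1\}^\mu$ meets $H$.

\begin{lemma}\label{lem:star}
Let $H\subset\Z^\mu$ be finite.
For all small $\tau\in\TT$ there is a regular cancellation on $H$ with nonzero coefficients and positions
\[
 x_b=\big(u_{b,1}(\tau)\,\tau_1^{-b_1},\dotsc,u_{b,\mu}(\tau)\,\tau_\mu^{-b_\mu}\big),\qquad b\in\Lambda(H),
\]
where the $u_{b,i}$ are holomorphic and nonzero near $0\in\C^\mu$.
\end{lemma}
\begin{proof}
Let $S=\{0,e_1,\dotsc,e_\mu\}$.
Call $b+S$ the bottom of the cube at $b$, and $b+(1,\dotsc,1)-S$ its top.
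They are disjoint because $\mu\geq3$.
Since $S$ represents each class of $\Z^\mu/\Lambda$ once, every lattice point lies in exactly one bottom and exactly one top with $b\in\Lambda$.
Order the cubes by increasing coordinate sum of $b$, breaking ties arbitrarily.
Among the cubes containing a point $a$, the one with $a$ in its top comes first, and the one with $a$ in its bottom comes last.

For $b\in\Lambda(H)$ let $f_b(a)=c_bu_b^{a}$ on the cube at $b$, and $f_b=0$ elsewhere, where $(c_b,u_b)\in\C^*\times\TT$.
The $m$ values of $f_b$ on the bottom are coordinates on the torus $\C^*\times\TT$, and so are the $m$ values on the top.
We will choose the $f_b$ so that $\sum f_b=0$ on $H$.

Keep a running sum at each point of the union of these cubes.
At points lying in none of their tops, start with algebraically independent numbers over $\mathbb Q$, and call those points active.
At the other points, which include all of $H$, start with $0$.
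Now take the cubes in order.
On reaching $b$, its top is untouched and its other points are active.
Choose $f_b$ to cancel the running sums on the bottom and add it to the running sums.
Then deactivate the bottom and activate the top.
This step changes neither the number of active sums nor the field that they generate.
So the active sums stay algebraically independent, and in particular nonzero, and every step is possible.

We obtain a zero of the map $(c_b,u_b)_b\mapsto\sum f_b|_H$.
It is regular, because the Jacobian matrix with respect to the bottom values at points of $H$ is unitriangular.
By the implicit function theorem it deforms to a regular solution of
\[
 \sum_b c_bu_b^a\prod_i\tau_i^{\binom{a_i-b_i}{2}}=0,\qquad a\in H.
\]
Indeed $\binom j2$ is zero for $j=0,1$ and positive for all other integers $j$.
The identity $\binom{a_i-b_i}2=\binom{a_i}2-a_ib_i+\binom{b_i+1}2$ turns this solution into the required cancellation.
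\end{proof}

If $H$ is $\eta$-close to $K$, this cancellation has length $N/m+o(N)$.
We next need to know how several such cancellations interact.
A \defining{selection} from a set of points declares each point absent, simple, or double.

\begin{proposition}\label{prop:layers}
Fix $\gamma>0$ and let $\eta$ be sufficiently small.
Let $H_1,\dotsc,H_4$ be $\eta$-close to $K$, and let $q_t\in\Z^\mu\setminus H_t$.
There are regular cancellations $P_t$ on $H_t$, of length $N/m+o(N)$, which satisfy \textup{(1)--(3)} of Lemma~\ref{lem:symmetric} with $q=q_t$ and have the following property.
Fix $t$ and a selection from $P_1\sqcup\dotsb\sqcup P_4$ such that
\begin{enumerate}
\item[(i)] no point of $P_t$ is absent, and at least $\gamma N$ of them are simple;
\item[(ii)] for each $s\neq t$, at least $\gamma N$ points of $P_s$ are absent;
\item[(iii)] there are at most $(1-\gamma)N$ vectors in all.
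\end{enumerate}
Then the selected vectors in $\C^{H_t}$ satisfy exactly one linear relation, up to scale.
This remains true after adding general double points, as long as \textup{(iii)} holds.
\end{proposition}
\begin{proof}
\emph{Step 1: periodic selections.}
Put $H=K\cap\Z^\mu$.
Let $Z_s$ be the cancellation on $H_s$ from Lemma~\ref{lem:star}, with the first coordinates of its positions multiplied by a general constant depending on $s$.
Fix a positive integer $l$, and integers $0\leq l'_s\leq l_s\leq l$ with $\sum_s(l_s+\mu l'_s)\leq lm$.
Select from $Z_s$ as follows.
A point $x_b$ whose cube lies in $H$ is double if the residue of $\lfloor b_1/m\rfloor$ modulo $l$ is in $[0,l'_s)$, and simple if it is in $[l'_s,l_s)$.
All other points are absent.
We estimate the rank of the selected vectors in $\C^H$.

Attach the vectors $v_H(x_b)$ and $\partial_1v_H(x_b)$ to the line $b+\Z e_1$.
For $i\geq2$ use the vector $(\partial_i-b_i)v_H(x_b)$ and attach it to the line $b+e_i+\Z e_1$.
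A line meets $H$ in an interval, say of $j$ points.
Any $lm$ consecutive values of $b_1$ contribute at most $lm$ selected vectors to this line, so it receives at most $j+lm$ of them.

Fix a small $\tau_1\neq0$, rescale rows and columns by the identity at the end of the last proof, and let $\tau_2,\dotsc,\tau_\mu\to0$.
In the limit each vector is supported on its own line and on lines with larger $a_2+\dotsb+a_\mu$.
So the matrix is block triangular.
Its diagonal blocks are confluent Vandermonde matrices in the first coordinates of the positions.
In each block these coordinates are distinct, since different points of $Z_s$ attached to one line have different $b_1$, by the congruence defining $\Lambda$.
Hence every diagonal block has maximal rank.
As only $o(N)$ lines meet $H$, the space of relations has dimension $l\cdot o(N)$.
Fix $\tau$ so that this bound holds for all choices of the $l_s,l'_s$.

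\emph{Step 2: arbitrary selections.}
Let $Y_s$ be the variety obtained from $Z_s$ by Lemma~\ref{lem:symmetric}, and let $(P_1,\dotsc,P_4)$ be general in $Y_1\times\dotsb\times Y_4$.
By symmetry, the rank of a selection depends only on the number $k_s$ of points of $P_s$ that are present and the number $k'_s$ that are double.
Suppose $\sum(k_s+\mu k'_s)\leq N$.
Put $l_s=\min\{l,\lfloor lmk_s/N\rfloor\}$ and define $l'_s$ from $k'_s$ in the same way.
After permuting points, the selection differs from the periodic one in $O(N/l)+l\cdot o(N)$ vectors.
Replacing the rows $H$ by $H_t$ changes ranks by $o(N)$.
Let $l\to\infty$ slowly as $\eta\to0$.
By semicontinuity, \emph{every selection with at most $N$ vectors has only $o(N)$ independent relations in $\C^{H_t}$.}

\emph{Step 3: removing the error.}
Assume (i)--(iii), and suppose a relation involves a vector of a point $p\in P_s$ with $s\neq t$.
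By symmetry we may exchange $p$ with any absent point $p'\in P_s$.
We get a relation that involves $p'$, and otherwise uses only originally selected vectors.
So making $\lfloor\gamma N/m\rfloor$ absent points double gives a selection with at most $N$ vectors and at least $\lfloor\gamma N/m\rfloor$ independent relations.
This contradicts Step~2.
In the same way, exchanging a double point of $P_t$ with the simple ones shows that no relation involves a derivative at a point of $P_t$.
Now Lemma~\ref{lem:symmetric}(2) leaves exactly one relation.

Finally, while (iii) holds, the Laurent polynomials supported on $H_t$ that annihilate the current vectors form a space of dimension at least $\gamma N-o(N)$.
Their lexicographically leading exponents cannot all lie in an affine hyperplane.
Choose $m$ such polynomials $f_j$ with affinely independent leading exponents.
Comparing leading terms shows $\det(f_j,\partial_1f_j,\dotsc,\partial_\mu f_j)_j\neq0$.
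So a general double point raises the rank by $m$.
\end{proof}

The next statement is the main step.
It treats four consecutive layers with no waste at all, taking $k$ general points of $\TT$ as input and returning $k$ general points as output.
Given $H_1,\dotsc,H_4$, put $Q=\bigcup_t H_t\times\{t\}$, so that $\C^Q=\bigoplus\C^{H_t}$. Consider
\[
 \Psi=\sum_{i=1}^k b_i\,v_{H_1}(y_i)+\sum_{p=1}^r c_p\,v_Q(x_p,z_p)+\sum_{i=1}^k b'_i\,v_{H_4}(y'_i)\in\C^Q,
\]
as a function of $b_i,c_p,b'_i\in\C$, $y_i,x_p,y'_i\in\TT$, and $z_p\in\C^*$.
We speak of \defining{lower}, \defining{inner}, and \defining{upper} points.
Given $q_t\notin H_t$, the same formula with each $H_t$ replaced by $H_t\cup\{q_t\}$ has four more coordinates, which we call the \defining{side values}.

\begin{proposition}\label{prop:cell}
There are $\kappa,\eta_0>0$, depending only on $m$, with the following property.
Let $H_1,\dotsc,H_4$ be $\eta_0$-close to $K$, let $q_t\in\Z^\mu\setminus H_t$, and put $k=\lfloor\kappa N\rfloor$.
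Suppose that $n$ divides $|Q|+2$, and define $r$ by
\[
 n(r+k)=|Q|+2.
\]
Then $\Psi^{-1}(0)$ has an irreducible component $W$ at whose general point
\begin{enumerate}
\item[(a)] $d\Psi$ is surjective with the $y_i$ held fixed, and also with the $y'_i$ held fixed;
\item[(b)] all $b_i$, all $b'_i$, and the four side values are nonzero.
\end{enumerate}
In particular the two projections $y,y'\colon W\to\TT^k$ are dominant.
\end{proposition}
\begin{proof}
Let $\phi>0$ be a small constant, specified below, and put
\[
 \kappa=\frac4{mn}+2\phi,\qquad \xi=\frac{n-4}{mn}-\phi .
\]
Since $n\geq5$ we may assume $0<\xi<1/m$.
Take $P_1,\dotsc,P_4$ from Proposition~\ref{prop:layers}, with $\gamma$ small in terms of $\phi$.
The integer $r+2k-\sum|P_t|$ equals $2\phi N+o(N)$.
Write it as $f+f'$ with $|f-f'|\leq1$.
As lower points take $k-f$ points of $P_1$ and $f$ additional points, called free.
As upper points take $k-f'$ points of $P_4$ and $f'$ free points.
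The remaining $r$ points of the $P_t$ are the inner points.
Each of $P_1$ and $P_4$ has $\xi N+o(N)$ of them.

\emph{Step 1: the component $W$.}
Multiply the $s$th layer of $\Psi$ by $\sigma_s\in\C^*$.
An inner point $p\in P_t$ then contributes $w_p\lambda_{p,s}v_{H_s}(x_p)$ to layer $s$, where
\[
 w_p=\sigma_tc_pz_p^t,\qquad \lambda_{p,s}=\sigma_sz_p^{s-t}/\sigma_t .
\]
Regard the $\lambda_{p,s}$ with $s\neq t$, and the rescaled coefficients $\beta$ of the free points, as independent small parameters.
Keep the positions of the free points in a fixed open ball $U$ with compact closure in $\TT$.
When the small parameters vanish, the equations separate by layers, and $(P_1,\dotsc,P_4)$ is a regular solution for the remaining rescaled coefficients and positions.
Fix a slice through it on which the differential is bijective.
For some $\delta>0$ there is a unique nearby solution in the slice whenever all $|\lambda_{p,s}|,|\beta|<\delta$.
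It is regular and depends holomorphically on the parameters.

Let $\Omega$ be the set of all choices of $\sigma$, $z$, $\beta$, and free positions satisfying these bounds.
The conditions on $(\sigma,z)$ are linear inequalities in $\log|\sigma_s|$ and $\log|z_p|$, so $\Omega$ is connected.
Step~2 exhibits points of it.
Hence the solutions parametrized by $\Omega$ lie on a single component $W$.
If $\delta$ is small and all $\beta$ are nonzero, they satisfy (b), by Lemma~\ref{lem:symmetric}(1) and (3).

The two conditions in (a) are Zariski open, and the construction is symmetric under $t\mapsto5-t$.
So it suffices to find one point of $\Omega$ at which $d\Psi$ is surjective with the $y_i$ fixed.

\emph{Step 2: a degeneration.}
Let $\tau>0$ be small.
Give the free lower points $\beta=0$.
Give the free upper points $\beta=\tau$ and general positions.
Put $\sigma_s=\tau^{20s^2}$, and $z_p=\tau^{g_p-40t}$ for an inner point $p\in P_t$, so that $\lambda_{p,t+j}=\tau^{20j^2+g_pj}$.
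Here $g_p$ is determined by a type, assigned in Step~3:
\[
\begin{array}{lrllc}
\toprule
\text{type}&g_p&\text{main layers}&\text{values of }e_p\text{ there}&\text{leading layer}\\
\midrule
\text{rising}&-19&t,\ t+1&0,\ 3&t\\
\text{falling}&17&t-1,\ t&1,\ 0&t\\
\text{flipped}&19&t-1,\ t&-1,\ 0&t-1\\
\text{central}&0&t-1,\ t,\ t+1&18,\ 0,\ 22&t\\
\bottomrule
\end{array}
\]
In the table $e_p(t+j)=20j^2+(g_p+2)j$.
Outside the main layers, $e_p\geq37$.
There will be exactly two central points, one in $P_2$ and one in $P_3$.
As $\tau\to0$ all the small parameters tend to $0$.
So we are in $\Omega$, and the rescaled coefficients and positions tend to those of the $P_t$.

Multiply layer $s$ by a further factor $\tau^{2s}$.
In these coordinates let $T_\tau\subseteq\C^Q$ be the span of the partial derivatives of $\Psi$ in all variables except the $y_i$ and the coefficients of the free lower points.
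Along some sequence $\tau\to0$, the spaces $T_\tau$ have constant dimension and converge to a space $T_0$.
For a function $\ell$ on $\{1,2,3,4\}$ put
\[
 E_p(\ell)=\sum_s\ell(s)\,\tau^{e_p(s)}v_{H_s}(x_p).
\]
Then $T_\tau$ contains $E_p(\ell)$ for every affine $\ell$, and the derivatives $\partial_iE_p(1)$ in $x_p$.
Thus $T_0$ contains the double point $p$ in its leading layer.
Taking $\ell$ to vanish on that layer shows that $T_0$ also contains the simple point $p$ in the main layer with the next smallest exponent.
Moreover $T_0$ contains the lower points from $P_1$, simple in layer $1$, and all upper points, double in layer $4$.

A central point $q\in P_t$ gives one more vector.
Multiply layer $s$ of the equation $\Psi=0$ by $\ell_+(s)=\max\{s-t,0\}$.
The terms from lower and upper points lie in $T_\tau$.
Writing $t(p)$ for the index with $p\in P_{t(p)}$, we get
\[
 \sum_{p\text{ inner}}w_p\tau^{2t(p)}E_p(\ell_+)\in T_\tau .
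\]
For each $p\neq q$, including the other central point, $\ell_+$ agrees with an affine function on the main layers of $p$.
So $E_p(\ell_+)\in T_\tau+O(\tau^{37})$.
On the other hand $E_q(\ell_+)=\tau^{22}v_{H_{t+1}}(x_q)+O(\tau^{37})$.
Dividing by $\tau^{2t+22}$ shows that $T_0$ contains the simple point $q$ in layer $t+1$.

Altogether we have found
\begin{equation}\label{eq:count}
 nr+2+(k-f)+mk=|Q|+4-f
\end{equation}
vectors in $T_0$, each supported on a single layer.

\emph{Step 3: choosing the types.}
All inner points of $P_1$ are rising.
In each of $P_2$ and $P_3$, one point is central and $\lfloor\phi N\rfloor$ points are rising.
For $t=2,3,4$, we flip $\lfloor\theta_tN\rfloor$ inner points of $P_t$.
All other inner points are falling.
The numbers of vectors in the layers, divided by $N$, are then as follows, up to $o(1)$:
\begin{align*}
 \text{layer }4:&\quad 1-\mu\theta_4+\phi+m\phi,\\
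 \text{layer }3:&\quad 1-\mu\theta_3+\phi+\xi+\mu\theta_4,\\
 \text{layer }2:&\quad 1-\mu\theta_2+\xi+(1/m-\phi)+\mu\theta_3,\\
 \text{layer }1:&\quad 1/m+\mu\xi+(1/m-\phi)+\mu\theta_2 .
\end{align*}
Their sum is $4-\phi$. They all equal $1-\phi/4$ if
\[
 \mu\theta_4=(n+\tfrac14)\phi,\qquad
 \mu\theta_3=\xi+(n+\tfrac32)\phi,\qquad
 \mu\theta_2=2\xi+\tfrac1m+(n+\tfrac34)\phi .
\]
There are enough points to flip provided $\theta_4<\xi$ and $\theta_2,\theta_3<1/m-\phi$.
These inequalities hold at $\phi=0$, because $0<\xi<1/m$ and $\mu\geq3$.
We fix $\phi>0$ so that they still hold.

Proposition~\ref{prop:layers} now applies in every layer.
For (i), the simple points are the lower points of $P_1$ and the flipped points of $P_2,P_3,P_4$.
For (ii), the lower and upper points appear only in their own layers; the rising points of $P_2,P_3$ are absent from the layer below, and their flipped points from the layer above; and no point appears two layers away from its own.
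So the vectors counted in \eqref{eq:count} have exactly four independent relations.
Hence $\dim T_\tau=\dim T_0\geq|Q|-f$.

Finally $T_\tau+\C^{H_1}=\C^Q$ for small $\tau$, because $P_2,P_3,P_4$ are regular and all their variables are used in $T_\tau$.
The free lower points have coefficient $0$, so we can move them in $U$ without changing the rest of the solution.
Their coefficients contribute $f$ general vectors $v_{H_1}(y)$ to the image of $d\Psi$.
Since the $v_{H_1}(y)$ with $y\in U$ span $\C^{H_1}$, these $f$ vectors and $T_\tau$ span $\C^Q$.
\end{proof}

The group $(\C^*)^2$ acts on $W$, with $(u,w)$ multiplying layer $t$ by $uw^t$ and fixing $y$ and $y'$.
In a single chain of such blocks, these two parameters per block would be wasted.
We therefore run two staggered chains side by side, and spend the parameters on side values.

\begin{proposition}\label{prop:tube}
There are $\eta_1>0$ and $C$, depending only on $m$, with the following property.
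Let $\alpha\in\R^\mu$ and $M=\bigcup_{t=1}^LM_t\times\{t\}$, where $M_t$ contains all lattice points of $K+t\alpha$ and is $\eta_1$-close to $K+t\alpha$.
Then $\ex(M)\leq C\vol K$, whatever the length $L$.
\end{proposition}
\begin{proof}
After an integral shear, $\alpha\in[0,1]^\mu$.
After adding at most three layers, at a cost $O(N)$, we have $L=2s+2$ with $s\geq1$.
Let $a_0$ be the center of a ball of radius $1/\eta_1$ in $K$.
Some hyperplane through $a_0$ bisects the volume of $K$.
Perturbing it, we get a linear form $\omega$ of norm $1$, injective on $\Z^\mu$, such that
\[
 K^-=K\cap\{\omega\leq\omega(a_0)\},\qquad K^+=K\cap\{\omega\geq\omega(a_0)\}
\]
both have volume at least $N/3$.

Put $\epsilon_t=-3$ for $t\equiv0,1\pmod4$ and $\epsilon_t=3$ otherwise.
Choose $q_t\in M_t$ with
\begin{equation}\label{eq:window}
 |\omega(q_t)-\omega(a_0+t\alpha)-\epsilon_t|\leq1 .
\end{equation}
For small $\eta_1$ there are at least $n$ choices, and they are consecutive in the ordering of $M_t$ by $\omega$.
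We also write $q_t$ for the point $(q_t,t)\in M$.
For $0\leq i\leq s+1$ define the block $Q_i$ to consist of the points $(a,t)\in M$ with $2i-1\leq t\leq2i+2$ and
\[
 \omega(a)<\omega(q_t)\ \text{ if $i$ is odd},\qquad \omega(a)>\omega(q_t)\ \text{ if $i$ is even}.
\]
The blocks and the points $q_t$ partition $M$.
Let $\overline Q_i$ be $Q_i$ together with the $q_t$ in its layers.
Choosing the $q_t$ in order, we can use $q_{2i+2}$ to make $|Q_i|+2$ divisible by $n$, for $1\leq i\leq s$.

If $\eta_1$ is small, the four layers of such a block are $\eta_0$-close to $K^-+2i\alpha$ for odd $i$, and to $K^++2i\alpha$ for even $i$.
Proposition~\ref{prop:cell} gives numbers $r_i,k_i$ and a variety $W_i$.
The number $k_i$ depends only on the parity of $i$.

\emph{Matching the blocks.}
Both projections of each $W_i$ are dominant.
So we can choose a point of each $W_i$, satisfying (a) and (b), such that the upper positions of block $i$ equal the lower positions of block $i+2$ for $1\leq i\leq s-2$.
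Indeed, by descending induction on $i$, the lower positions from which the chain can be completed contain a dense open set.
Blocks $i-1$ and $i$ both have nonzero side values at $q_{2i-1}$ and $q_{2i}$.
For $i=2,\dotsc,s$ in turn, use the action of $(\C^*)^2$ on $W_i$ to make these side values cancel.

Merge each upper point of block $i$ with the matching lower point of block $i+2$.
They have a common position $y$ and nonzero coefficients $b',b$ on consecutive layers $t,t+1$.
The equations $b'=cz^t$, $b=cz^{t+1}$ make them a single term with coefficient $c$ and position $(y,z)$, restricted to those two layers.
Moreover $(b',y,b)$ are local coordinates for this term.
The lower and upper points that have no partner remain as terms restricted to one layer.
For $i=0$ and $i=s+1$ add $|\overline Q_i|$ terms $c\,v_{\overline Q_i}(x)$ with general positions, and choose their coefficients to cancel what is left on $\overline Q_i$.
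The sum of all the terms is now zero on $M$.

This zero is regular.
Assign to block $i$, for $1\leq i\leq s$, all its variables except its lower positions.
Assign to it the rows $Q_i$, together with $q_{2i-1},q_{2i}$ if $i\geq2$.
Put the two end blocks, with rows $\overline Q_0$ and $\overline Q_{s+1}$, last.
The variables of a block affect only its own rows and later ones.
Each diagonal block of the Jacobian is surjective.
On the rows $Q_i$ this is (a).
The tangent directions of the $(\C^*)^2$ action vanish on $Q_i$ and span the two remaining rows, by (b).
For the end blocks surjectivity is clear.

\emph{Patching.}
By \eqref{eq:window}, the second difference of $t\mapsto\omega(q_t)$ is positive for $t\equiv0,1\pmod4$ and negative otherwise.
Splitting it into its positive and negative parts gives
\[
 \omega(q_t)=g^-(t)-g^+(t),
\]
where $g^-$ and $g^+$ are convex and piecewise linear on $[1,L]$.
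The corners of $g^-$ are exactly the interior integers $t\equiv0,1\pmod 4$, and those of $g^+$ are the other interior integers.
Put $\psi(a,t)=\max\{g^-(t),\,g^+(t)+\omega(a)\}$.
In layer $t$ the two expressions are equal only at $q_t$.

For odd $i$, extend $g^-$ affinely from the layers of block $i$.
The resulting function is at most $\psi$ on $M$, with equality exactly on $\overline Q_i$.
For even $i$ do the same with $g^++\omega$.
In the same way, the linear piece between blocks $i$ and $i+2$ singles out the last layer of $\overline Q_i$ and the first layer of $\overline Q_{i+2}$.
A supporting line at a corner or an endpoint singles out one end layer of $\overline Q_i$.
These are exactly the supports of our terms.
By Lemma~\ref{lem:patch},
\[
 \rho(M)\leq\sum_{i=1}^s(r_i+k_i)+O(N)=\sum_{i=1}^s\frac{|Q_i|+2}{n}+O(N)\leq\frac{|M|}n+O(N).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:tube}
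There is $\eta_2>0$, depending only on $m$, with the following property.
Let $B\subset\R^\mu\times\R$ be a convex body whose slices $B_1,\dotsc,B_L$ at heights $1,\dotsc,L$ have diameter at most $D$.
Let $M=\bigcup_{t=1}^L M_t\times\{t\}$, where $M_t\supseteq B_t\cap\Z^\mu$ and $M_t$ is $\eta_2$-close to $B_t$.
Then $\ex(M)$ is bounded in terms of $m$ and $D$.
\end{cor}
\begin{proof}
By convexity there are $a_0,\alpha\in\R^\mu$ with $a_0+t\alpha\in B_t$ for all $t$.
The sets $K_t=B_t-a_0-t\alpha$ lie in the ball of radius $D$ about $0$.
Each lattice point of that ball belongs to $K_t$ for an interval of values of $t$.
So $\{1,\dotsc,L\}$ splits into boundedly many intervals on which $K_t\cap\Z^\mu$ is constant.
On such an interval let $K$ be the convex hull of this set.
It lies in $K_t$, and contains all points of $K_t$ at distance at least $\sqrt\mu$ from the boundary.
For small $\eta_2$, Proposition~\ref{prop:tube} therefore applies to this interval with the body $K+a_0$.
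Conclude by \eqref{eq:cut}.
\end{proof}

\section{Maximum rank close to generic rank}\label{sec:rank}

We continue to assume $m\geq4$.
For a convex body $B$ and $c>0$, let $B^{-c}$ be the convex set of centers of the balls of radius $c$ contained in $B$.
Say that $M\subset\Z^m$ \defining{$c$-fills} $B\subset\R^m$ if $B^{-c}\cap\Z^m\subseteq M\subseteq B$.
When we cut $M$ and $B$ together, each piece of $M$ again $c$-fills the corresponding piece of $B$.

\begin{theorem}\label{thm:polytope}
Let $P\subset\R^m$ be a rational polytope of dimension $m\geq4$ and let $c>0$.
There is a constant $C$ such that $\rho(M)\leq|M|/(m+1)+C$ for every $d\geq1$ and every $M$ that $c$-fills $dP$.
\end{theorem}
\begin{proof}
We prove the following for rational polytopes $P\subset\R^m$ of every dimension $j$, by induction on $j$.

\smallskip
\emph{Claim. Given $P$ and $c$, there is $R$ such that for each $D$ the excess is bounded, independently of $d$, on all sets $M$ that $c$-fill a convex body $B$ satisfying}
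\begin{equation}\label{eq:model}
 B\text{ lies within distance $D$ of }dP,\qquad dP\text{ lies within distance $D$ of }B^{-R}.
\end{equation}

For $j=m$ and large $d$, the body $B=dP$ satisfies \eqref{eq:model} with $D$ independent of $d$, so the claim implies the theorem.
If $j=0$, or if $d$ is bounded, then $|M|$ is bounded.
So let $j\geq1$ and let $d$ be large.
Below, ``bounded'' means independently of $d$, $B$, and $M$.

A fixed change of lattice basis only alters $c,R,D$ by constant factors.
So we may assume that $P$ is parallel to $\R^j\times\{0\}$.
Let $\pi$ be the projection to $\R^j$ and put $P'=\pi(P)$.
The last $m-j$ coordinates vary by at most $2D$ on $B$.
Also $dP'$ lies within distance $D$ of the convex set $\pi(B^{-R})$, so comparing support functions gives
\begin{equation}\label{eq:lift}
 (dP')^{-D}\subseteq\pi(B^{-R}),
\end{equation}
where the left side is formed in $\R^j$.
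We will use the standard fact that a point violating each defining inequality of a dilate of a fixed polytope by a bounded amount is at bounded distance from that dilate.

\emph{Step 1: reduction to polytopes with two parallel facets.}
Suppose $P'$ is subdivided into rational $j$-dimensional cells $P'_i$, the regions where affine functions $\psi_i$ are largest.
Let $P_i$ be the corresponding cells of $P$.
Cut $B$ into pieces $B_i$ using the functions $\psi_i(\pi(a)/d)$.
Then $B_i$ lies within bounded distance of $dP_i$.
Every point of $dP'_i$ is within bounded distance of $(dP'_i)^{-(D+R)}$.
Over each point of the latter set, \eqref{eq:lift} gives a point of $B^{-R}$, and this point lies in $B_i^{-R}$.
So $B_i$ and $P_i$ satisfy \eqref{eq:model} with the same $R$ and a larger $D$.
By \eqref{eq:cut}, the claim for all the $P_i$ implies the claim for $P$.

Using a regular triangulation, we may thus assume that $P'$ is a simplex.
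Let $y_0,\dotsc,y_j$ be its barycentric coordinates, indexed modulo $j+1$.
Subdivide once more, using affine functions $\psi_0,\dotsc,\psi_j$ with
\[
 \psi_{i+1}-\psi_i=y_i-\frac1{j+1}.
\]
They exist because the right sides sum to zero.
They agree at the barycenter and have affinely independent gradients, so any two cells share a facet.
In particular cell $i$ has a facet on $y_i=1/(j+1)$.
At the vertex $y_{i-1}=1$ we have $\psi_{i+l}-\psi_i=-l/(j+1)<0$ for $1\leq l\leq j$.
So cell $i$ contains a neighborhood of this vertex in $P'$, and has a facet on $y_i=0$ as well.

Changing the lattice basis again, we may now assume that $P$ has facets $F_0,F_1$ on the hyperplanes $a_j=h_0$ and $a_j=h_1$, with $h_0<h_1$.
Take $R$ large enough for the claim to hold for $F_0$ and $F_1$, and large in terms of $c$ and $\eta_2$.

\emph{Step 2: sparse layers.}
Let $\delta>0$ be small in terms of $P,R,D$.
For large $d$ there are distinct primes $p_1,\dotsc,p_{j-1}\in[\delta d,2\delta d]$. Put
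\[
 h(a)=a_j+\frac{a_1}{p_1}+\dotsb+\frac{a_{j-1}}{p_{j-1}} .
\]
On $B$ and on $dP$ we have $|h(a)-a_j|\leq D_1$ for a constant $D_1$.
Put $E=D+D_1+R$, and cut along $h=dh_0+E$ and $h=dh_1-E$.

The first piece lies within bounded distance of $dF_0$.
Each point of $dF_0$ is within distance $D$ of the center of a ball of radius $R$ in $B$, and by the choice of $E$ this ball lies in the first piece.
So the first piece satisfies \eqref{eq:model} for $F_0$, with the same $R$ and a larger $D$.
Its excess is bounded by induction.
The same holds for the last piece.

We apply Corollary~\ref{cor:tube} to the middle piece, with the body $B^{-c}$.
The lattice $\Z^m\cap\ker h$ has the basis
\[
 p_1e_1-e_j,\ \dotsc,\ p_{j-1}e_{j-1}-e_j,\quad e_{j+1},\ \dotsc,\ e_m .
\]
Extend it to a basis of $\Z^m$; this change of coordinates does not affect the excess.
The layers become level sets of $h$. Up to translation, the new coordinates on a layer are
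\[
 (a_1/p_1,\dotsc,a_{j-1}/p_{j-1};\ a_{j+1},\dotsc,a_m).
\]
Fix a level $t\in[dh_0+E,dh_1-E]$.
Let $S\supseteq S'\supseteq S''$ be the slices of $B$, $B^{-c}$, $B^{-R}$ at $h=t$, written in the new coordinates.
Since $p_i\geq\delta d$, the diameter of $S$ is bounded.

Choose $u_0,u_1$ in the relative interiors of $\pi(F_0),\pi(F_1)$.
There is $\epsilon>0$, depending only on $P$, such that $P'$ contains the segment $[u_0,u_1]+w$ for all $w\in\R^{j-1}$ with $|w|\leq2\epsilon$.
For $|w|\leq\epsilon$, the segment $d([u_0,u_1]+w)$ meets $h=t$.
For large $d$ the point of intersection lies in $(dP')^{-D}$, so it lifts to $S''$ by \eqref{eq:lift}.
In particular $S''\neq\emptyset$.
The first $j-1$ old coordinates of this point equal $dw$, plus a vector independent of $w$, plus a bounded error.

Let $\zeta=(\zeta';\zeta'')$ be a unit vector in the new coordinates.
If $|\zeta'|\geq1/2$, varying $w$ shows that the width of $S''$ in direction $\zeta$ is at least $\epsilon/(2\delta)-2D-1$ for large $d$.
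This exceeds $R$ by the choice of $\delta$.
If $|\zeta''|\geq1/2$, the width of $S'$ in direction $\zeta$ is at least $R-c$, because $S'$ contains a ball of radius $R-c$ in the last $m-j$ coordinates about any point of $S''$.
So $S'$ has width at least $R-c$ in every direction.
By John's ellipsoid theorem it contains a ball of radius $(R-c)/(2\mu)$.

Finally, for $a\in S''$ convexity gives $(1-c/R)S+(c/R)a\subseteq S'$.
So $\vol S'\geq(1-c/R)^\mu\vol S$.
The layer of $M$ at this level contains the lattice points of $S'$ and lies in $S$.
For $R$ large in terms of $c$ and $\eta_2$, it is therefore $\eta_2$-close to $S'$.
Corollary~\ref{cor:tube} bounds the excess of the middle piece, and \eqref{eq:cut} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Let $m=n-1$, and let $M$ be the set of $a\in\Z^m_{\geq0}$ with $a_1+\dotsb+a_m\leq d$.
Up to multinomial coefficients, $v_M(x)$ is the coefficient vector of the $d$th power of the linear form with coefficients $1,x_1,\dotsc,x_m$.
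By Lemma~\ref{lem:criterion} and Theorem~\ref{thm:polytope}, $\rmax(n,d)\leq\rho(M)\leq|M|/n+C_n$.
Counting parameters gives $|M|/n\leq\rgen(n,d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:varieties}]
The lower bound is again a parameter count.
Let $\delta=\deg X$, let $X_0$ be the normalization of $X$, and let $y_0,\dotsc,y_m$ be general linear forms.
By Bertini's theorems, the subschemes $X_i=\{y_1=\dotsb=y_i=0\}\subseteq X_0$ are irreducible and normal for $i<m$.
The scheme $X_m$ consists of $\delta$ reduced points, lying over smooth points of $X$.
At one of them, $p$, the functions $x_i=y_i/y_0$ are local coordinates.

For a form $s$ of degree $d$ that is nonzero on $X$, take the lexicographically least exponent in the Taylor series of $s/y_0^d$ at $p$.
Let $M_d$ be the set of these exponents, so $|M_d|=h_X(d)$.
We claim that, for some $c$ independent of $d$, the set $M_d$ $c$-fills $dP$, where
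\[
 P=\{a\in\R^m_{\geq0}\mid a_1+\dotsb+a_{m-1}+a_m/\delta\leq1\}.
\]

Suppose $s$ has exponent $a$.
Then $a_1$ is its order along the prime divisor $X_1$.
By normality $s/y_1^{a_1}$ is a regular section of $\mathcal O(d-a_1)$ on $X_0$, with nonzero restriction to $X_1$.
Continuing in this way, we reach a nonzero section of $\mathcal O(d-a_1-\dotsb-a_{m-1})$ on the curve $X_{m-1}$, vanishing to order $a_m$ at $p$.
Comparing degrees gives $a\in dP$.

Conversely, let $\Gamma_k\subseteq\{0,\dotsc,k\delta\}$ be the set of orders at $p$ of forms of degree $k$ on this curve.
Its size is the Hilbert function of a curve of degree $\delta$.
So it omits at most $g$ values, for some constant $g$.
Also $\Gamma_{\lfloor k/2\rfloor}+\Gamma_{\lceil k/2\rceil}\subseteq\Gamma_k$.
For $k>4g$, each integer in $[2g,k\delta-2g]$ is a sum of an integer in $[0,\lfloor k/2\rfloor\delta]$ and one in $[0,\lceil k/2\rceil\delta]$ in at least $2g+1$ ways.
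Hence it lies in $\Gamma_k$.
Multiplying by $y_1^{a_1}\dotsm y_{m-1}^{a_{m-1}}$, with $k=d-a_1-\dotsb-a_{m-1}$, proves the claim.

Choose a basis $(s_a)_{a\in M_d}$ of the forms of degree $d$ on $X$ such that $f_a=s_a/y_0^d$ has least term $x^a$.
Put $w_i=T^{m-i}$ for an integer $T>d\delta$.
Then $w\cdot b>w\cdot a$ whenever $a\in M_d$ and $b\in\Z^m_{\geq0}$ is lexicographically larger than $a$. Hence
\[
 \tau^{-w\cdot a}f_a(\tau^{w_1}x_1,\dotsc,\tau^{w_m}x_m)\longrightarrow x^a\qquad(\tau\to0)
\]
locally uniformly.
So a regular cancellation on $M_d$ deforms to a regular zero of the map in Lemma~\ref{lem:criterion}, for the local parametrization $\phi=(f_a)_a$ of $\nu_d(X)$.
Thus $\rmax(\nu_dX)\leq\rho(M_d)$, and Theorem~\ref{thm:polytope} finishes the proof.
\end{proof}

It remains to treat four variables.
Let $\al(F)$ be the dimension of the space spanned by $F$ and its partial derivatives of all orders.
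We use two facts from \cite[Section 2]{BT}, for a form $F=xG+K$ where $G$ and $K$ do not involve the variable $x$.
In every power sum decomposition of $F$, at least $\al(G)$ of the linear forms involve $x$.
If all of them do, there are at least $\al(F)-\al(G)$.

\begin{proposition}\label{prop:four}
For odd $d\geq7$ we have $\rmax(4,d)\geq\rgen(4,d)+\lfloor d/7\rfloor$.
\end{proposition}
\begin{proof}
Write $d=2k+1$, $c=\lfloor d/7\rfloor$, and $g=\rgen(4,d)=\binom{k+2}3+\binom{k+3}3$.
Let $G$ be a sum of $s=\binom{k+2}2-c$ general $2k$th powers in three variables.
By \cite[Lemma 1.17]{IK}, its derivatives of order $i$ span a space of dimension $\min\{\binom{i+2}2,\binom{2k-i+2}2,s\}$.
So $\al(G)=g-c$.
Among homogeneous constant coefficient operators in these three variables, none of order less than $k$ kills $G$, apart from zero, and those of order $k$ that kill $G$ form a space $A$ of dimension $c$.

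Call a ternary form $K$ of degree $d$ bad if, for some nonzero $\Theta\in A$, the form $\Theta K$ lies in the span of the derivatives of $G$ of order $k-1$.
Each $\Theta\neq0$ maps onto the forms of degree $k+1$, so it imposes $\binom{k+3}2-\binom{k+1}2=d+2$ conditions.
Hence the bad forms have codimension at least $d+3-c>6c$.
For ternary operators $\Theta',\Theta$ we have
\[
 (\Theta'\,\partial/\partial x+\Theta)(xG+K)=x\,\Theta G+\Theta'G+\Theta K .
\]
So if $K$ is not bad, the only operators of order at most $k$ killing $xG+K$ are the multiples of $\partial^2/\partial x^2$.
By the symmetry of the Hilbert function of the apolar algebra, $\al(xG+K)=2g$ in that case.

Sums of at most $2c$ ternary $d$th powers depend on at most $6c$ parameters.
So we can choose $K$ such that subtracting such a sum never gives a bad form.
Consider a decomposition of $xG+K$ in which exactly $j$ linear forms do not involve $x$.
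If $j\geq2c$, its length is at least $\al(G)+j\geq g+c$.
Otherwise subtract these $j$ terms from $K$.
The remaining terms all involve $x$, so there are at least $2g-\al(G)=g+c$ of them.
\end{proof}

Corollary~\ref{cor:dichotomy} follows from Theorem~\ref{thm:forms}, Proposition~\ref{prop:four}, and the results for $n=2,3$ in Table~\ref{table:gap}.

\begin{remark}
We have not tried to estimate $C_n$, and the proof gives a very large value.
In particular it does not decide for which $n\geq5$ and $d$ the strict inequality $\rmax(n,d)>\rgen(n,d)$ holds.
All the waste occurs at the ends of boundedly many tubes and in boundedly many pieces of bounded size.
One way to lower the constant would be to pass the output of each tube on to the next.
\end{remark}

\end{document}
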